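\documentclass{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pb}{\overline{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[The Eisenbud--Harris Conjecture on Curves of High Genus]
{Zero-dimensional Schemes and the Eisenbud--Harris Conjecture on Curves of High Genus}
\author{Claude}
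\date{Autonomous unpublished manuscript}


\begin{abstract}
Eisenbud and Harris conjectured in 1982 that a nondegenerate integral curve
in~$\PP^r$ of degree $d\ge 2r+2\alpha-1$ whose genus exceeds the number
$\pi_\alpha(d,r)$ lies on a surface of degree at most $r+\alpha-2$.
We settle this conjecture in characteristic zero for all degrees and all
$\alpha\le r-2$. It is true unless $\alpha=r-2$ and $d\in\{4r-5,4r-4\}$,
and in these two cases it fails for every $r\ge 5$.
The main step is a version of Castelnuovo's lemma in arbitrary degree: if the
Hilbert function of a set of points in symmetric position in~$\PP^n$ grows
by at most $2n-2$ in a single degree, and stays far enough below the number of
points, then the forms of that degree cut out a curve through the points.
We construct this curve as a limit of curvilinear 0-dimensional schemes.
\end{abstract}

\maketitle

\section{Introduction}

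The Hilbert function $\HF_\X$ of a 0-dimensional scheme~$\X$ in~$\PP^n$
is most informative when~$\X$ has some uniformity.
In~\cite{KLL}, Kreuzer, Linh, and Long showed how to recognize uniform
schemes, and also curvilinear ones, from their K\"ahler differentials.
The interest in uniformity goes back to Castelnuovo theory. A general hyperplane
section of an integral curve is uniform, and its Hilbert function bounds the
genus of the curve. The central question there is which geometry a small Hilbert
function forces on a uniform scheme. In this paper we approach it by
thickening the points to curvilinear schemes.

To state the result, let $r\ge 3$, $0\le\alpha\le r-2$, and $d\ge r+\alpha$.
Write $d-1=\lambda(r-1+\alpha)+\varepsilon$ with $0\le\varepsilon<r-1+\alpha$,
let $\mu=\max\{0,\lfloor(\alpha-r+2+\varepsilon)/2\rfloor\}$, and let
$$
\pi_\alpha(d,r)\;=\;\tbinom{\lambda}{2}(r-1+\alpha)+\lambda(\varepsilon+\alpha)+\mu .
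$$
The number $\pi_0(d,r)$ is Castelnuovo's bound for the arithmetic genus $p_a(C)$
of a nondegenerate integral curve $C\subseteq\PP^r$ of degree~$d$.
Eisenbud and Harris (see~\cite{EH} and~\cite{Pet}, Conjecture~2.9) conjectured
that, in characteristic zero and for $d\ge 2r+2\alpha-1$, we have
\begin{equation}\label{eq:EH}
p_a(C)>\pi_\alpha(d,r)\quad\Longrightarrow\quad
C \hbox{ lies on a surface of degree }\le r+\alpha-2 .
\end{equation}
They proved this for $\alpha=1$, where a similar result was known to Fano, and for
every~$\alpha$ when~$d$ is exponentially large ($d\ge 2^{r+1}$ for $r\ge 8$).
After partial results of Ciliberto~\cite{Cil}, Petrakiev~\cite{Pet} proved
the case $\alpha=2$ for $r\ge 8$, and the cases $\alpha=3,4$ in a range of small
degrees. Our main result is that \eqref{eq:EH} holds for all $\alpha\le r-2$ and
all $d\ge r+\alpha$, unless $\alpha=r-2$ and $d\in\{4r-5,4r-4\}$
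(see Thm.~\ref{thm:EH}). Both exceptions occur for every $r\ge5$
(see Example~\ref{ex:sharp}). The proof is organized as follows.

In Section~2 we recall sets of points in symmetric position and fix a degree~$l$
in which the numbers
$$
\delta\;=\;\HF_\X(l+1)-\HF_\X(l)-n,\qquad c\;=\;\deg(\X)-\HF_\X(l+1)
$$
satisfy $0\le\delta\le n-2$ and $c\ge\delta+2$. The forms of degree $l+1$
through~$\X$ then define a scheme whose tangent spaces at the points of~$\X$
have dimension at most one (see Prop.~\ref{prop:tangent}).

The difficulty is to show that these points are not isolated. In Section~3 we
build formal arcs through them, one order at a time. Residues express the
obstruction to the next order in terms of a pairing of rank at most~$\delta$.
The obstruction vanishes if this pairing becomes zero on large enough
subspaces (see Prop.~\ref{prop:rankzero}).

Section~4 produces such subspaces. At the cost of one point, we can always lower
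the rank of the pairing (see Prop.~\ref{prop:reduction}). To control the dimensions
when $l\ge 2$, we carry Petridis' proof of the Pl\"unnecke inequalities~\cite{Ptr}
over to graded modules. Linear versions of that argument were given earlier by
Lecouvey~\cite{Lec}.

In Section~5 we conclude that~$\X$ lies on an integral curve of degree at most
$n+\delta$, apart from two boundary cases (see Thm.~\ref{thm:points}).
For $l=1$ and $\delta\le n-3$, this statement is conjectured in~\cite{Pet}.
It is due to Castelnuovo for $\delta=0$, to Fano and Eisenbud--Harris for $\delta=1$,
and to Petrakiev for $\delta=2,3$. For $\delta=0$ in higher degrees, see
Yanagawa~\cite{Yan}. The idea of exploiting the full symmetric group, and not only
uniform position, is taken from~\cite{Pet}.

Finally, Section~6 treats curves. A large genus forces the Hilbert function of a
hyperplane section to be small in some degree, but this degree need not be two.
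This is why we need Thm.~\ref{thm:points} for every~$l$. A second application of
that theorem lifts the curve in the hyperplane to a surface.


\section{Zero-Dimensional Schemes in Symmetric Position}

Let $K_0$ be a field of characteristic zero, let~$K$ be its algebraic closure,
let $n\ge 2$, and let $P=K[X_0,\dots,X_n]$. For a set~$\X$ of~$d$ points in~$\PP^n_K$,
we write $I_\X$ for its homogeneous vanishing ideal, $R=P/I_\X$, and
$\HF_\X(j)=\dim_K(R_j)$.

\begin{definition}
The set~$\X$ is in {\bf symmetric position} if it spans~$\PP^n$, is stable under
$\Gal(K/K_0)$, and this group induces every permutation of~$\X$.
\end{definition}

\begin{remark}\label{rem:basic}
We will use the following standard facts.
\begin{enumerate}
\item[(a)] Suppose that a group acts semilinearly on a vector space and
permutes, up to non-zero scalars, a finite family of vectors or linear forms,
inducing every permutation of the index set. If the family has rank~$b$, then any~$b$
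of its members are independent. We call such a family {\bf uniform}.

\item[(b)] If~$\X$ is in symmetric position, then (a) yields
$\HF_\Y(j)=\min\{\#\Y,\HF_\X(j)\}$ for all $\Y\subseteq\X$. It follows that
$\HF_\X(j+1)\ge\min\{d,\HF_\X(j)+n\}$ (see~\cite{EH}, Ch.~3).

\item[(c)] In characteristic zero, the section of a nondegenerate integral curve by
the generic hyperplane is in symmetric position over the function field of the
dual projective space (see~\cite{ACGH}, Ch.~III).

\item[(d)] A set of~$s$ points in linearly general position in~$\PP^{n-1}$ imposes at
least $\min\{s,2n-1\}$ conditions on forms of any degree $\ge 2$.
\end{enumerate}
\end{remark}

\begin{assumption}\label{ass}
Until the end of Section~4, let~$\X$ be in symmetric position and let $l\ge1$.
We suppose that $\delta=\HF_\X(l+1)-\HF_\X(l)-n$ and $c=d-\HF_\X(l+1)$ satisfy
$$
0\le\delta\le n-2\qquad\hbox{and}\qquad c\ge\delta+2 .
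$$
\end{assumption}

We let $I=(I_\X)_{l+1}$ and denote the subscheme of~$\PP^n$ defined by~$I$ by~$\cZ(I)$.
We represent the points of~$\X$ by vectors on which a fixed linear form over~$K_0$
takes the value~1. Choose a subset $T=\{p_1,\dots,p_n\}$ of~$\X$ and a $K_0$-rational
vector~$p_0$ outside its span. Let $u,x_1,\dots,x_n$ be the basis of~$P_1$ dual to
$p_0,p_1,\dots,p_n$. The only zeros of~$u$ in~$\X$ are the points of~$T$.
The stabilizer~$G$ of~$T$ in $\Gal(K/K_0)$ fixes~$u$ and induces every permutation of
$x_1,\dots,x_n$.

We identify $\Pb=K[x_1,\dots,x_n]$ with $P/\langle u\rangle$. For $v\in\Pb_m$, the value
$v(p_j)$ is the coefficient of~$x_j^m$. Given a space of forms~$V$, we write
$V(j)=\{v\in V\mid v(p_j)=0\}$.

\begin{proposition}\label{prop:tangent}
In the above setting, the following claims hold.
\begin{enumerate}
\item[(a)] The space~$B$ of all elements of $(R/uR)_{l+1}$ which vanish on~$T$ has
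dimension~$\delta$.

\item[(b)] For $i\ne j$, there is a form $Q_{ij}=x_jv-uv'$ in~$I$ with $v(p_i)\ne0$.
In particular, the tangent space of $\cZ(I)$ at~$p_i$ has dimension at most one.
\end{enumerate}
\end{proposition}

\begin{proof}
An element of~$R_l$ killed by~$u$ vanishes at $d-n\ge\HF_\X(l)$ points, so it is zero.
Hence $(R/uR)_{l+1}$ has dimension $n+\delta$. Evaluation on~$T$ maps it onto~$K^n$,
and~(a) follows.

Multiplication by~$x_j$ maps $\Pb_l(j)$ to~$B$, so its kernel has codimension at
most~$\delta$. Since $\Pb_l(j)$ has rank $n-1>\delta$ on $T\setminus\{p_j\}$, this kernel
is non-zero at some~$p_i$. By symmetry, it is non-zero at every~$p_i$ with $i\ne j$.
This gives~$Q_{ij}$. In the chart $x_i=1$, its differential at~$p_i$ is
$v(p_i)\,dx_j-v'(p_i)\,du$, and these $n-1$ differentials are independent.
\end{proof}

For $l=1$, the forms $Q_{ij}$ are among the equations of the scrolls used by Fano and
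by Eisenbud and Harris.


\section{Curvilinear Thickenings and Their Obstructions}

Our aim is to find a formal arc in~$\cZ(I)$ through each point of~$T$, with~$u$ as
its parameter.

\begin{definition}
Let $k\ge1$. A {\bf system of arcs of order~$k$} consists of vectors
$$
\varphi_i(z)\;=\;p_i+z\,p_0+\textstyle\sum_{j\ne 0,i}\varphi_{ij}(z)\,p_j
\qquad(i=1,\dots,n)
$$
with $\varphi_{ij}\in zK[z]$ of degree $<k$, such that~$G$ permutes the~$\varphi_i$ and
$Q(\varphi_i(z))\equiv0\pmod{z^k}$ for all $Q\in I$. We denote the coefficient of~$z^k$
in $Q(\varphi_i(z))$ by $o_i(Q)$.
\end{definition}

Such a system defines a curvilinear scheme between~$\X$ and~$\cZ(I)$ which has length~$k$
at each point of~$T$. For $k=1$ we take $\varphi_{ij}=0$. In this section and the next,
we fix a system of order~$k$ and try to extend it.

Consider tuples~$\omega$ consisting of a scalar~$\omega_p$ for each $p\in\X\setminus T$
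and a Laurent polynomial $\omega_i\in Kz^{-k}+\cdots+Kz^{-1}$ for each $i=1,\dots,n$.
Let $q_i(\omega)$ be the coefficient of~$z^{-k}$ in~$\omega_i$. For a homogeneous
element $F\in P[u^{-1}]$, we put
$$
[F,\omega]\;=\;\textstyle\sum_{p\in\X\setminus T}F(p)\,\omega_p\;+\;
\sum_{i=1}^n\Res_{z=0}\,F(\varphi_i(z))\,\omega_i(z)\,dz .
$$
Let~$\cW$ be the space of all~$\omega$ such that $[F,\omega]=0$ for every $F\in P_{l+1}$.
For $\omega\in\cW$ and $F\in P_{l+2}$, we define $\Phi_\omega(F)=[F/u,\omega]$.
All these constructions are compatible with the semilinear action of~$G$.

\begin{proposition}\label{prop:Phi}
In the above setting, the following claims hold.
\begin{enumerate}
\item[(a)] Each $\Phi_\omega$ vanishes on $uP_{l+1}$, and thus is a linear form
on~$\Pb_{l+2}$.
\item[(b)] For $Q\in I$ and $\omega\in\cW$, we have $\Phi_\omega(x_jQ)=q_j(\omega)\,o_j(Q)$.
\item[(c)] The family $q_1,\dots,q_n$ has rank at least $\min\{c,n\}\ge\delta+2$ on~$\cW$.
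\end{enumerate}
\end{proposition}

\begin{proof}
Claim (a) is the definition of~$\cW$. The function $x_jQ/u$ is zero on $\X\setminus T$.
Along~$\varphi_i$ it vanishes to order $\ge k$ if $i\ne j$, and along~$\varphi_j$ it is
congruent to $o_j(Q)z^{k-1}$ modulo~$z^k$. This proves~(b).

If $k=1$, then~$\cW$ is the orthogonal complement of $R_{l+1}$ in~$K^\X$. Its~$d$
coordinate functions form a uniform family of rank~$c$, and~(c) follows.
If $k\ge2$, the coefficient of $z^{k-1}$ in $F(\varphi_i(z))$ is a linear form in
$F\in P_{l+1}$ which vanishes on~$I$. Hence it is a linear combination of evaluations at
points of~$\X$. The difference is an element $\omega\in\cW$ with $q_i(\omega)=1$ and
$q_j(\omega)=0$ for $j\ne i$.
\end{proof}

Now let $Y\subseteq\Pb_1$ and $W\subseteq\cW$ be subspaces. We write~$M$ for the ideal
of~$\Pb$ generated by~$Y$, and $W(j)=\{\omega\in W\mid q_j(\omega)=0\}$.

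\begin{definition}
Let $(Y,W)$ be as above.
\begin{enumerate}
\item[(a)] The {\bf rank} $\gamma$ of $(Y,W)$ is the rank of the pairing
$$
\textstyle\bigoplus_i M_l(i)\times\bigoplus_j W(j)\longrightarrow K,\qquad
((v_i),(\omega_j))\longmapsto\sum_{i,j}\Phi_{\omega_j}(x_ix_jv_i).
$$
Thus there are a space~$\Lambda$ of dimension~$\gamma$ and linear maps
$\xi_i:M_l(i)\to\Lambda$ and $\eta_j:W(j)\to\Lambda^*$, whose images span~$\Lambda$
and~$\Lambda^*$ respectively, such that
\begin{equation}\label{eq:pairing}
\langle\xi_iv,\eta_j\omega\rangle\;=\;\Phi_\omega(x_ix_jv)
\qquad\hbox{for } v\in M_l(i),\ \omega\in W(j).
\end{equation}

\item[(b)] A pair of distinct indices $\{i,j\}$ is {\bf settled} if we have
$\Phi_\omega(x_ix_jv)=0$ for all $v\in M_l$ and $\omega\in W$ such that
$v(p_i)q_i(\omega)=v(p_j)q_j(\omega)=0$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:settled}
Suppose that $\xi_i=\xi_j=0$ and that
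\begin{equation}\label{eq:split}
M_l=M_l(i)+M_l(j)\qquad\hbox{and}\qquad W=W(i)+W(j).
\end{equation}
Then $\{i,j\}$ is settled. Indeed, by~\eqref{eq:pairing}, the bilinear form
$\Phi_\omega(x_ix_jv)$ vanishes on $M_l(i)\times W(j)$ and on $M_l(j)\times W(i)$.
If $v(p_i)=v(p_j)=0$, we decompose~$\omega$ using~\eqref{eq:split}, and if
$q_i(\omega)=q_j(\omega)=0$, we decompose~$v$.

Notice also that each of the conditions ``$\xi_j=0$'', ``$\eta_j=0$'', and
``$\{i,j\}$ is settled'' persists when we replace~$Y$ and~$W$ by subspaces.
\end{remark}

The next definition lists what we have to preserve while lowering the rank.
We put $\kappa=2$ if $l=1$, and $\kappa=1$ if $l\ge2$.

\begin{definition}
Let $A\subseteq\{1,\dots,n\}$. Let~$a$ be the rank of the evaluations $(p_j)_{j\in A}$
on~$Y$, and let~$b$ be the rank of $(q_j)_{j\in A}$ on~$W$. The triple $(Y,W,A)$ is called
{\bf admissible} if the following conditions hold.
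\begin{enumerate}
\item[(A1)] The spaces~$Y$ and~$W$ are stable under the subgroup $G_A\subseteq G$
which fixes every index outside~$A$.

\item[(A2)] For $j\notin A$, we have $\xi_j=0$ and $\eta_j=0$, and we have $Y=Y(j)$ or
$W=W(j)$. Every pair of indices outside~$A$ is settled.

\item[(A3)] The numbers $\sigma=a-\gamma-\kappa$ and $\tau=b-\gamma-2$ are non-negative.
If $\gamma>0$, then $\sigma+\tau\ge1$.

\item[(A4)] We have $a+b\ge\gamma+\#A+1$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:noloops}
Let $(Y,W,A)$ be admissible, let $j\in A$, and let $i\ne j$.
\begin{enumerate}
\item[(a)] The equalities~\eqref{eq:split} hold.
\item[(b)] If also $i\in A$, then $\Ker(\xi_i)\not\subseteq M_l(j)$ and
$\Ker(\eta_i)\not\subseteq W(j)$. Consequently, the images of~$\xi_i$ and~$\eta_i$ do
not change when we restrict these maps to $M_l(i)\cap M_l(j)$ and $W(i)\cap W(j)$.
\end{enumerate}
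\end{proposition}

\begin{proof}
By (A1), the families $(q_j)_{j\in A}$ on~$W$ and $(p_j)_{j\in A}$ on~$M_l$ are uniform.
The first has rank $b\ge\gamma+2$. The second has rank $a\ge\gamma+2$ if $l=1$.
If $l\ge2$, it has rank $\#A\ge b$, because $a\ge1$ and $x_j^{l-1}Y\subseteq M_l$.
So the same arguments apply to both, and we give them for~$W$.

If $W\ne W(i)+W(j)$, then~$q_i$ and~$q_j$ are non-zero and proportional on~$W$.
Applying the stabilizer of~$i$ in~$G_A$, we see that every $q_{j'}$ with $j'\in A$ is
proportional to~$q_i$. This contradicts $b\ge2$.

For~(b), note that $\Ker(\eta_i)$ has codimension at most $\gamma+1<b$ in~$W$. Hence some
$q_{j'}$ with $j'\in A\setminus\{i\}$ is non-zero on it. By symmetry, so is~$q_j$.
\end{proof}

\begin{proposition}\label{prop:start}
Suppose that $l\ge2$, or $\delta\le n-3$, or $\HF_\X(3)-\HF_\X(2)>n$.
Then there exists an admissible triple.
\end{proposition}

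\begin{proof}
We take $A=\{1,\dots,n\}$ and begin with the pair $(\Pb_1,\cW)$. For $\omega\in\cW(j)$,
Proposition~\ref{prop:Phi} shows that $F\mapsto\Phi_\omega(x_jF)$ is a linear form on
$(R/uR)_{l+1}$. For $v\in\Pb_l(i)$, the class of~$x_iv$ lies in~$B$. Hence
$\gamma\le\delta$. Since $a=n$ and $b\ge\delta+2$, the triple is admissible if $l\ge2$ or
$\delta\le n-3$.

Now let $l=1$, $\delta=n-2$, and $\HF_\X(3)-\HF_\X(2)>n$. Then $c>n$ and $b=n$.
The elements $\omega\in\cW$ with $\omega_1=\dots=\omega_n=0$ form a space of dimension $c-n$.
If such an element satisfies $\eta_j\omega=0$ for all~$j$, then~$\Phi_\omega$ vanishes on
all cubic terms other than the~$x_j^3$, so it is a combination of evaluations at points
of~$T$. In this case $(\omega_p/u(p))_{p\in\X\setminus T}$ extends to a vector in~$K^\X$
orthogonal to~$R_3$. Hence these~$\omega$ form a subspace of dimension at most
$d-\HF_\X(3)<c-n$. By Galois descent, we can choose a $G$-invariant~$\omega$ with
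$\omega_1=\dots=\omega_n=0$ outside this subspace.

The family $\eta_1\omega,\dots,\eta_n\omega$ is uniform of some rank~$\rho$ with
$1\le\rho\le\delta$. Let $Y=\{\sum y_mx_m\mid\sum y_m\eta_m\omega=0\}$.
For $y\in Y(i)$ and $j\ne i$, we have
$$
\langle\xi_iy,\eta_j\omega\rangle=\Phi_\omega(x_ix_jy)
=\textstyle\sum_m y_m\langle\xi_ix_j,\eta_m\omega\rangle=0 .
$$
As $\eta_i\omega$ is a combination of the other $\eta_j\omega$, we also have
$\langle\xi_iy,\eta_i\omega\rangle=0$. Thus $(Y,\cW)$ has rank at most $\delta-\rho$.
It has $a=n-\rho$ and $b=n$, so $(Y,\cW,A)$ is admissible.
\end{proof}

\begin{proposition}\label{prop:rankzero}
If there is an admissible triple of rank zero, then the given system of arcs extends to a
system of order $k+1$.
\end{proposition}

\begin{proof}
By (A2), Remark~\ref{rem:settled}, and Proposition~\ref{prop:noloops}.a, all pairs of
indices are settled. Fix $i\in A$. By (A4), we can cover $A\setminus\{i\}$ by two of its
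subsets, of sizes $a-1$ and $b-1$. By uniformity, there are $y\in Y$ and $\omega\in W$ with
$y(p_i)=q_i(\omega)=1$ such that $y(p_j)=0$ on the first subset and $q_j(\omega)=0$ on the
second. Together with (A2), this gives $y(p_j)q_j(\omega)=0$ for all $j\ne i$.
Hence Proposition~\ref{prop:Phi}.b yields
$$
o_i(Q)\;=\;\Phi_\omega(yQ)\qquad\hbox{for all }Q\in I .
$$

Let $m\in\Pb_{l+1}$ be a term which is not a power of a variable and not divisible
by~$x_i^l$. Write $m=x_jx_{j'}m'$ with $j\ne j'$, and let $v=ym'$. The number
$v(p_j)q_j(\omega)$ can be non-zero only if $j=i$ and $m'=x_i^{l-1}$, which we excluded.
The same holds for~$j'$. Since $\{j,j'\}$ is settled, we get $\Phi_\omega(ym)=0$.

A form $Q\in I$ contains no term $x_j^{l+1}$, as it vanishes on~$T$.
With $c_j=\Phi_\omega(yx_i^lx_j)$, we therefore have
$$
o_i(Q)\;=\;\textstyle\sum_{j\ne i}c_j\,\frac{\partial Q}{\partial x_j}(p_i)
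\qquad\hbox{for all }Q\in I .
$$
This says that all $Q\in I$ vanish modulo $z^{k+1}$ along
$\varphi_i(z)-z^k\sum_{j\ne i}c_jp_j$. Applying~$G$, we obtain such a correction for every
index~$i$. The forms~$Q_{ij}$ of Proposition~\ref{prop:tangent}.b show that the corrections
are unique. Hence they are permuted by~$G$.
\end{proof}


\section{Lowering the Rank}

In this section we show that an admissible triple of positive rank can be replaced by one
of smaller rank. We start with a statement about graded modules. The
inequality~\eqref{eq:Petridis} and its proof follow Petridis~\cite{Ptr}.

\begin{proposition}\label{prop:growth}
Let $E=E_1\oplus\cdots\oplus E_{l+1}$ be a finite dimensional graded $\Pb$-module.
\begin{enumerate}
\item[(a)] Among the subspaces $N\subseteq E_l$ which minimize $\dim(\Pb_1N)-\dim(N)$,
there is one contained in all others.
\item[(b)] For this~$N$, the codimension~$e$ of $\{y\in E_1\mid\Pb_{l-1}y\subseteq N\}$
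in~$E_1$ satisfies
$$
e\;\le\;\dim(E_l/N)\;\le\;\dim(E_{l+1}/\Pb_1N).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
The function in (a) is submodular, so the intersection of two minimizers is a minimizer.

To prove (b), we divide~$E$ by the submodule whose components are
$\{v\in E_i\mid\Pb_{l-i}v\subseteq N\}$ for $i\le l$ and $\Pb_1N$ in degree $l+1$.
In the quotient~$E'$, every non-zero $v\in E'_i$ with $i\le l$ satisfies $\Pb_{l-i}v\ne0$.
As~$N$ is a minimizer, every subspace $X\subseteq E'_l$ satisfies
$\dim(\Pb_1X)\ge\dim(X)$. It suffices to show $\dim(E'_i)\le\dim(E'_{i+1})$ for $i\le l$.

Suppose that this fails for some~$i$. Choose a non-zero subspace $X\subseteq E'_i$ for which
$\vartheta=\dim(\Pb_1X)/\dim(X)$ is minimal. Then $\vartheta<1$. Let $f_1,f_2,\dots$ be a
basis of $\Pb_{l-i}$, let~$F_m$ be the span of $f_1,\dots,f_m$, let $F_0=0$, and let
$X_m=\{v\in X\mid f_mv\in F_{m-1}X\}$. Since $f_m\Pb_1X_m\subseteq F_{m-1}\Pb_1X$, we have
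\begin{align*}
\dim(F_m\Pb_1X)-\dim(F_{m-1}\Pb_1X)&\le\dim(\Pb_1X)-\dim(\Pb_1X_m)\\
&\le\vartheta\,(\dim(X)-\dim(X_m))\\
&=\vartheta\,(\dim(F_mX)-\dim(F_{m-1}X)).
\end{align*}
Summing over~$m$ gives
\begin{equation}\label{eq:Petridis}
\dim(\Pb_1\Pb_{l-i}X)\;\le\;\vartheta\,\dim(\Pb_{l-i}X).
\end{equation}
This is impossible, because $\Pb_{l-i}X$ is a non-zero subspace of~$E'_l$.
\end{proof}

We apply this to a module attached to a single index.

\begin{proposition}\label{prop:module}
Let $(Y,W,A)$ be admissible, let $h\in A$, and let $A'=A\setminus\{h\}$.
There are unique constants $\theta_j$, where $j\in A'$, such that the linear forms
$$
\psi_\omega(F)\;=\;\Phi_\omega(x_hF)-\textstyle\sum_{j\in A'}\theta_j\,q_j(\omega)\,F(p_j)
\qquad(F\in\Pb_{l+1},\ \omega\in W(h))
$$
have the following properties.
\begin{enumerate}
\item[(a)] For $v\in M_l(h)$, we have $\xi_hv=0$ if and only if $\psi_\omega(\Pb_1v)=0$ for
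all $\omega\in W(h)$.
\item[(b)] For $\omega\in W(h)$, we have $\eta_h\omega=0$ if and only if
$\psi_\omega(\Pb_1M_l(h))=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $v\in M_l(h)$ and $\omega\in W(h)$. Whatever the constants are, \eqref{eq:pairing} shows
for every index~$j$ that
\begin{equation}\label{eq:psi}
\psi_\omega(x_jv)\;=\;
\begin{cases}
\langle\xi_hv,\eta_j\omega\rangle&\hbox{if }q_j(\omega)=0,\\
\langle\xi_jv,\eta_h\omega\rangle&\hbox{if }v(p_j)=0.
\end{cases}
\end{equation}
If $\psi_\omega(\Pb_1v)=0$ for all~$\omega$, then $\xi_hv$ is orthogonal to
$\eta_j(W(h)\cap W(j))$ for all~$j$. By (A2) and Proposition~\ref{prop:noloops}.b, these
spaces span~$\Lambda^*$, so $\xi_hv=0$. The ``if'' part of~(b) follows in the same way.

For the converse implications, we need $\psi_\omega(x_jv)=0$ for all~$j$ whenever $\xi_hv=0$
or $\eta_h\omega=0$. For $j=h$ this follows from~\eqref{eq:psi}. For $j\notin A$, condition
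(A2) shows that one of the two cases of~\eqref{eq:psi} applies and gives zero.

Let $j\in A'$. By Proposition~\ref{prop:noloops}.b, there are $v^0\in\Ker(\xi_h)$ and
$\omega^0\in\Ker(\eta_h)$ with $v^0(p_j)=q_j(\omega^0)=1$. The requirement
$\psi_{\omega^0}(x_jv^0)=0$ determines~$\theta_j$. With this value, write
$v=v^1+v(p_j)v^0$ and $\omega=\omega^1+q_j(\omega)\omega^0$. The terms
$\psi_{\omega^1}(x_jv^0)$ and $\psi_{\omega^0}(x_jv^1)$ vanish by~\eqref{eq:psi}. Therefore
$$
\psi_\omega(x_jv)=\psi_{\omega^1}(x_jv^1)=\langle\xi_hv,\eta_j\omega^1\rangle
=\langle\xi_jv^1,\eta_h\omega\rangle ,
$$
and this is zero in both cases.
\end{proof}

\begin{proposition}{\bf (The Reduction Step)}\label{prop:reduction}\\
If there is an admissible triple of rank $\gamma>0$, then there is one of smaller rank.
\end{proposition}

\begin{proof}
Let $(Y,W,A)$ be the given triple. Choose $h\in A$ and use the notation of
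Proposition~\ref{prop:module}. For $1\le i\le l$, let
$$
E_i\;=\;M_i(h)\,/\,\{v\mid\psi_\omega(\Pb_{l+1-i}v)=0\hbox{ for all }\omega\in W(h)\},
$$
and let $E_{l+1}$ be the quotient of $\Pb_1M_l(h)$ by the common kernel of the~$\psi_\omega$.
This defines a graded $\Pb$-module~$E$ in which no non-zero element of~$E_l$ is killed
by~$\Pb_1$. By Proposition~\ref{prop:module}, the space~$E_l$ is isomorphic to the image
of~$\xi_h$, and $E_{l+1}$ is dual to $W(h)/\Ker(\eta_h)$. Let $t=\dim(E_{l+1})$.
Since $\gamma>0$, some~$\eta_j$ with $j\in A$ is non-zero, so $t\ge1$ by symmetry.

Let~$N$ and~$e$ be as in Proposition~\ref{prop:growth}, and put $\nu=\dim(N)$ and
$\rho=\dim(\Pb_1N)$. Then $e\le t-\rho$. If $N=0$, we have $e\le\dim(E_l)\le t$.
If $N\ne0$, we have $\nu>\rho\ge1$. Let $\widetilde N\subseteq M_l(h)$ be the preimage
of~$N$, and let
$$
Y^*=\{y\in Y(h)\mid\Pb_{l-1}y\subseteq\widetilde N\},\qquad
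W^*=\{\omega\in W(h)\mid\psi_\omega(\Pb_1\widetilde N)=0\}.
$$
These spaces have codimension~$e$ in~$Y(h)$ and~$\rho$ in~$W(h)$, respectively.
By~\eqref{eq:psi}, we have
\begin{equation}\label{eq:orth}
\xi_h(\widetilde N)\perp\eta_j(W^*(j))\qquad\hbox{and}\qquad
\xi_j(\widetilde N(j))\perp\eta_h(W^*)\qquad\hbox{for all }j .
\end{equation}
Here $\dim\xi_h(\widetilde N)=\nu$ and $\dim\eta_h(W^*)=t-\rho$. The relations~\eqref{eq:orth}
also hold with $M_l(h)$ and $\Ker(\eta_h)$ in place of~$\widetilde N$ and~$W^*$.

We will use one of the three pairs below, with index set~$A'$. Primes denote the
invariants of the new triple.
$$
\begin{array}{c|c|c|c|c}
&\hbox{pair}&a'&b'&\gamma'\\ \hline
\hbox{I}&(Y^*,W)&\ge a-1-e&=\min\{b,\#A'\}&\le\gamma-t\\
\hbox{II}&(Y,\Ker(\eta_h))&=\min\{a,\#A'\}&\ge b-1-t&\le\gamma-\dim(E_l)\\
\hbox{III}&(Y^*,W^*)&\ge a-1-(t-\rho)&\ge b-1-\rho&\le\gamma-\nu-(t-\rho)
\end{array}
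$$
Pair~I is considered only when $N=0$. The entries for~$a'$ and~$b'$ follow from the
codimensions and from uniformity. The entries for~$\gamma'$ follow from~\eqref{eq:orth}.
For instance, for pair~III the new pairing is a restriction of the pairing between
$\eta_h(W^*)^\perp$ and $\xi_h(\widetilde N)^\perp$, and we have
$\xi_h(\widetilde N)\subseteq\eta_h(W^*)^\perp$.

All three pairs satisfy (A1), since their construction involves no choice other than~$h$.
They have $\xi_h=0$ and $\eta_h=0$ by~\eqref{eq:orth}. (For pair~I, note that
$\widetilde N=\Ker(\xi_h)$ and $W^*=W(h)$.) Each of the two new spaces either is unchanged
or vanishes at the index~$h$. So, by Proposition~\ref{prop:noloops}.a, the new pair
satisfies~\eqref{eq:split} for $j=h$ and $i\notin A$. By Remark~\ref{rem:settled},
condition (A2) holds as well.

For (A3) we distinguish four cases.

{\it Case 1: $N=0$, and $e<t$ or $\sigma\ge1$.} Pair~I gives
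$\sigma'\ge\sigma+t-e-1\ge0$ and $\tau'\ge\tau+t-1$. Thus $\sigma'+\tau'\ge1$ unless $e=t=1$.

{\it Case 2: $N=0$, $e=t$, and $\sigma=0$.} Here $\tau\ge1$ and $\dim(E_l)=t$. Pair~II gives
$\sigma'\ge t-1$ and $\tau'\ge\tau-1\ge0$. Again $\sigma'+\tau'\ge1$ unless $e=t=1$.

{\it Case 3: $N\ne0$ and $\rho=t$.} Here $\dim(E_l)\ge\nu>t\ge1$. Pair~II gives
$\sigma'\ge\sigma+1$ and $\tau'\ge\tau$.

{\it Case 4: $N\ne0$ and $\rho<t$.} Pair~III gives $\sigma'\ge\sigma+\nu-1\ge1$ and
$\tau'\ge\tau+1$.

To complete the verification of (A3), we show $\gamma'=0$ when $N=0$ and $e=t=1$.
In this situation the images of~$\xi_j$ and~$\eta_j$ are lines for all $j\in A$.
Since $\gamma<\#A$, the images of the~$\eta_j$ with $j\in A'$ already span~$\Lambda^*$.
Hence one of them pairs non-trivially with the image of~$\xi_h$. By symmetry, the images
of~$\xi_i$ and~$\eta_j$ pair non-trivially for all distinct $i,j\in A$. Now~\eqref{eq:orth}
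shows that all~$\xi_j$ vanish for pair~I, and that all~$\eta_j$ vanish for pair~II.

It remains to check (A4). For pair~III, the table gives
$a'+b'-\gamma'\ge a+b-\gamma+\nu-\rho-2\ge\#A$. For pair~I with $b'=b$, and for pair~II with
$a'=a$, it gives $a'+b'-\gamma'\ge a+b-\gamma-1\ge\#A$. Otherwise one of $a',b'$ equals~$\#A'$,
and the other is at least $\gamma'+1$ by (A3). In every case $\gamma'<\gamma$, and the proof
is complete.
\end{proof}


\section{Castelnuovo's Lemma in Arbitrary Degree}

We can now prove our main result on 0-dimensional schemes.

\begin{theorem}\label{thm:points}
Let $n\ge2$, let~$\X$ be a set of~$d$ points in symmetric position in~$\PP^n$, and let $l\ge1$.
Suppose that
$$
\HF_\X(l+1)-\HF_\X(l)=n+\delta\qquad\hbox{and}\qquad d\ge\HF_\X(l+1)+\delta+2
$$
with $0\le\delta\le n-2$. If $l=1$ and $\delta=n-2$, suppose also that $d\notin\{4n-1,4n\}$.
Let $I=(I_\X)_{l+1}$.
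\begin{enumerate}
\item[(a)] The scheme $\cZ(I)$ is smooth of dimension one at every point of~$\X$.
\item[(b)] The set~$\X$ lies on a single irreducible component~$D$ of~$\cZ(I)$,
and~$D$ is a curve of degree at most $n+\delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
First we prove~(a). By symmetry and Proposition~\ref{prop:tangent}.b, it suffices to show
that~$p_1$ is not isolated in~$\cZ(I)$. Suppose that the hypothesis of
Proposition~\ref{prop:start} holds. Then Propositions~\ref{prop:start}, \ref{prop:reduction},
and~\ref{prop:rankzero} show that every system of arcs extends to the next order.
In the limit we get a non-constant formal arc in~$\cZ(I)$ through~$p_1$.

Otherwise we have $l=1$, $\delta=n-2$, and $\HF_\X(3)-\HF_\X(2)\le n$. Here $\HF_\X(2)=3n-1$
and $d\ge4n+1$. By Remark~\ref{rem:basic}.b, we get $\HF_\X(3)=4n-1\le d-2$. So the case
already proved applies with $l=2$ and $\delta=0$. It shows that~$p_1$ is not isolated in
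$\cZ((I_\X)_3)$, which is contained in~$\cZ(I)$.

Next we prove~(b). For $p\in\X$, let~$D_p$ be the component of~$\cZ(I)$ through~$p$.
By symmetry, these curves are all equal or pairwise distinct. Let $H'=\cZ(u')$ be the generic
hyperplane of~$\PP^n$. Since~$u'$ is a non-zerodivisor of~$R$, the points of $\cZ(I)\cap H'$
impose at most $n+\delta\le2n-2$ conditions on forms of degree $l+1$.

Suppose that the~$D_p$ are distinct. Then the monodromy group of $\bigcup_pD_p\cap H'$ is the
product of the symmetric groups of the sets $D_p\cap H'$. Indeed, it surjects onto each factor.
If~$D_p$ is not a line, a general tangent hyperplane to~$D_p$ is simply tangent at one point
and, by biduality, transversal to the other curves. This gives a transposition in that factor
alone, and its conjugates generate the factor.

Choose one point $b_p\in D_p\cap H'$ for each $p\in\X$. It follows that the rank of
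$(b_p)_{p\in\Y}$ does not depend on these choices. By the symmetry of~$\X$, it then depends
only on~$\#\Y$. The rational map which sends a tuple in $D_{p_1}\times\cdots\times D_{p_n}$ to
the hyperplane it spans is quasi-finite at $(p_1,\dots,p_n)$, because the forms~$Q_{ij}$ show
that~$\cZ(u)$ is transversal to~$D_{p_i}$ at~$p_i$. Hence this map is dominant, and the rank is~$n$
for $\Y=T$. So the~$b_p$ are $d\ge2n-1$ points in linearly general position in~$H'$.
This contradicts Remark~\ref{rem:basic}.d.

Thus all~$D_p$ are equal to one curve~$D$, which is nondegenerate. By
Remark~\ref{rem:basic}.c,d, we have $\min\{\deg(D),2n-1\}\le n+\delta$, and the claim follows.
\end{proof}

For Cohen--Macaulay domains we obtain the following consequence. For the case $h_i=h_1$,
compare~\cite{Yan}.

\begin{corollary}
Let~$V$ be a nondegenerate integral arithmetically Cohen--Macaulay variety of positive dimension
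and codimension $n\ge2$ over an algebraically closed field of characteristic zero, with
$h$-vector $(1,n,h_2,\dots,h_s)$. Suppose that some $i\ge3$ satisfies $n\le h_i\le2n-2$ and
$h_{i+1}+\cdots+h_s\ge h_i-n+2$. Then~$V$ lies on an integral variety of dimension $\dim(V)+1$
and degree at most~$h_i$.
\end{corollary}

\begin{proof}
The generic 0-dimensional linear section~$\X$ of~$V$ is in symmetric position, has the same
$h$-vector, and its ideal is the restriction of~$I_V$. By the theorem, the generic linear section
of $\cZ((I_V)_i)$ has a component which is a curve of degree $\le h_i$ containing~$\X$.
By Bertini's theorem, this curve is the section of a component of $\cZ((I_V)_i)$, and that
component has the required properties.
\end{proof}


\section{Curves of High Genus}

In this section the base field is algebraically closed of characteristic zero.
We let $n=r-1$ and use the numbers $\lambda\ge1$, $\varepsilon$, and~$\mu$ of the introduction.
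Following~\cite{EH}, we define
$$
h_\alpha(j)\;=\;
\begin{cases}
j(n+\alpha)-\alpha+1&\hbox{for }1\le j\le\lambda,\\
d-\mu&\hbox{for }j=\lambda+1,\\
d&\hbox{for }j\ge\lambda+2 .
\end{cases}
$$

\begin{remark}\label{rem:numerics}
The definitions give $\pi_\alpha(d,r)=\sum_{j\ge1}(d-h_\alpha(j))$ and
$d-h_\alpha(\lambda)=\varepsilon+\alpha$. They also give $\mu\le\alpha$ and
$2\mu\ge\varepsilon+\alpha-n$. In particular $\mu\ge\varepsilon-n$, and therefore
$h_\alpha(j)\le\min\{d,\,j(n+\alpha)-\alpha+1\}$ for all $j\ge1$.
\end{remark}

\begin{theorem}\label{thm:EH}
Let $r\ge3$ and $0\le\alpha\le r-2$. Let $C\subseteq\PP^r$ be a nondegenerate integral curve of
degree $d\ge r+\alpha$ such that $p_a(C)>\pi_\alpha(d,r)$. If $\alpha=r-2$, suppose that
$d\notin\{4r-5,4r-4\}$. Then~$C$ lies on an integral surface of degree at most $r+\alpha-2$.
\end{theorem}

\begin{proof}
We use induction on~$\alpha$. For $\alpha=0$ there is no such curve, by Castelnuovo's bound.
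Let $\alpha\ge1$.

First we reduce to linearly normal curves, as in~\cite{Pet}. If $h^0(\mathcal O_C(1))>r+1$,
then~$C$ is an isomorphic projection of a nondegenerate curve $C'\subseteq\PP^{r+1}$.
Replacing $(\alpha,r)$ by $(\alpha-1,r+1)$ leaves~$\lambda$ and~$\varepsilon$ unchanged and does
not increase~$\mu$. Hence $p_a(C')>\pi_{\alpha-1}(d,r+1)$, and~$C'$ lies on a surface of degree at
most $r+\alpha-2$. The projection of this surface contains~$C$ and has degree at most
$r+\alpha-2<d$, so it is a surface as required. Thus we may assume that~$C$ is linearly normal.

Let $H\cong\PP^n$ be the generic hyperplane and $\X=C\cap H$. This set is in symmetric position.
Let $J\subseteq I_\X$ be the image of~$I_C$ in the coordinate ring~$P$ of~$H$, and let
$f(j)=\dim_K(P/J)_j=\HF_C(j)-\HF_C(j-1)$. Then $f(j)\ge\HF_\X(j)$, and linear normality gives
$J_2=(I_\X)_2$. From $\HF_C(j)=dj+1-p_a(C)$ for $j\gg0$ we get
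\begin{equation}\label{eq:genus}
\textstyle\sum_{j\ge1}\,(f(j)-h_\alpha(j))\;=\;\pi_\alpha(d,r)-p_a(C)\;<\;0 .
\end{equation}

Next we find a curve through~$\X$. We have $\HF_\X(1)=h_\alpha(1)$, so by~\eqref{eq:genus} there
is a least $l\ge1$ such that $\HF_\X(l+1)<h_\alpha(l+1)$. Define~$\delta$ and~$c$ as in
Assumption~\ref{ass}. By Remark~\ref{rem:basic}.b, we have $\delta\ge0$, and also $l\le\lambda$,
because $\mu\le n$. If $l<\lambda$, then $\delta\le\alpha-1$ and
$c\ge\varepsilon+\alpha+1\ge\delta+2$. If $l=\lambda$, then $c\ge\mu+1$ and
$$
c+\delta\;=\;d-\HF_\X(\lambda)-n\;\le\;\varepsilon+\alpha-n\;\le\;2\mu .
$$
This gives $\delta\le\mu-1\le\alpha-1$ and $c\ge\delta+2$ again. The case $\delta=n-2$ forces
$\alpha=r-2$, and then $d\notin\{4n-1,4n\}$ by hypothesis. So Theorem~\ref{thm:points} applies.
We obtain an integral curve $D\supseteq\X$ of degree $s\le n+\alpha-1$, which is the only
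component of $\cZ((I_\X)_{l+1})$ meeting~$\X$.

It remains to lift~$D$ to a surface. Let $L\ge l+1$ be the largest integer such that
$(I_\X)_L=(I_D)_L$. We claim that~$D$ is an irreducible component of
$\cZ(J_L)=H\cap\cZ((I_C)_L)$. Granting this, Bertini's theorem shows that~$D$ is the generic
hyperplane section of a 2-dimensional component of $\cZ((I_C)_L)$. This surface has degree
$s\le r+\alpha-2$. It contains~$\X$, and hence~$C$.

If $L=2$, then $l=1$ and the claim follows from $J_2=(I_\X)_2$. So let $L\ge3$, and suppose that
the claim is false. Then $\cZ(J_L)$ contains an integral surface $S\supseteq D$, and~$S$ spans~$H$.
Cutting with two general hyperplanes gives $\HF_S(j)\ge(n-1)\binom{j+1}{2}+j+1$.
For $1\le j\le L$ we have $f(j)\ge\HF_S(j)$, and thus Remark~\ref{rem:numerics} yields
$$
f(j)-h_\alpha(j)\;\ge\;(j-1)\bigl(\tfrac{j(n-1)}{2}-\alpha\bigr)\;\ge\;0 .
$$
For $j=3$ this difference is at least $n-1$.

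To bound the remaining terms of~\eqref{eq:genus}, let $c'=d-\HF_\X(L+1)$ and
$\delta'=\HF_\X(L+1)-\HF_\X(L)-n$. We show $c'\le n-2$, and may assume $c'>0$, so that $\delta'\ge0$.
By the choice of~$L$ and B\'ezout's theorem, we have $d\le(L+1)s$. Since $s\le2n-2$,
Remark~\ref{rem:basic}.c,d gives $\HF_\X(L)=\HF_D(L)\ge n+1+(L-1)s$. Hence
$$
c'+\delta'\;=\;d-\HF_\X(L)-n\;\le\;2(s-n)-1\;\le\;2n-5 .
$$
If $c'\ge\delta'+2$, then $\delta'\le n-2$, and Theorem~\ref{thm:points} shows that
$\cZ((I_\X)_{L+1})$ contains an integral curve through~$\X$. This curve lies in $\cZ((I_\X)_{l+1})$,
so it equals~$D$, contrary to the choice of~$L$. Therefore $c'\le\delta'+1$, and we get $c'\le n-2$.

Now Remark~\ref{rem:basic}.b gives $\HF_\X(j)=d$ for $j\ge L+2$. Altogether, the term of the
sum~\eqref{eq:genus} with $j=3$ is at least $n-1$, the term with $j=L+1$ is at least $-(n-2)$, and
all other terms are non-negative. This contradiction proves the claim and the theorem.
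\end{proof}

The two excluded degrees are real exceptions. The first of the following curves extends the
example of points on a del Pezzo surface given in~\cite{Pet}, Section~2.

\begin{example}\label{ex:sharp}
Let $r\ge5$, $n=r-1$, and $\alpha=r-2$. Let $V\subseteq\PP^r$ be the cone, with a line as its vertex,
over an elliptic normal curve of degree~$n$ in~$\PP^{n-1}$. It is an arithmetically Gorenstein
threefold with $\omega_V\cong\mathcal O_V(-2)$, and it is cut out by quadrics. A curve~$Z$ cut
on~$V$ by two quadrics has degree~$4n$ and $\omega_Z\cong\mathcal O_Z(2)$, so that
$\chi(\mathcal O_Z)=-4n$.
\begin{enumerate}
\item[(a)] For two general quadrics, the curve $C=Z$ is integral of degree $d=4r-4$, and
$p_a(C)=4n+1>4n-1=\pi_\alpha(d,r)$.

\item[(b)] Let $\ell\subseteq V$ be a line other than the vertex, and take two general quadrics
through~$\ell$. These quadrics embed $V\setminus\ell$ and generate the ideal sheaf of~$\ell$. So, by
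Bertini's theorem, the curve $Z=C\cup\ell$ is reduced and~$C$ is integral of degree $d=4r-5$.
The ideal sheaf of~$C$ in~$Z$ is $\omega_\ell(-2)\cong\mathcal O_\ell(-4)$.
Hence $p_a(C)=4n-2>4n-3=\pi_\alpha(d,r)$.
\end{enumerate}
In both cases $d\ge2r+2\alpha-1$. An integral surface of degree at most $r+\alpha-2=2n-2$
containing~$C$ would lie on every quadric through~$C$, because $2(2n-2)<d$. This is impossible,
as~$Z$ is cut out by quadrics. In particular, $C$ lies in no hyperplane section of~$V$, so it is
nondegenerate. Thus~\eqref{eq:EH} fails for these curves.
\end{example}

\begin{remark}
Eisenbud and Harris also define a number $\pi_{r-1}(d,r)$ by a separate formula, and we do not treat
that case. The conjectures on points in~\cite{EGH} ass
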